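# A sharp gap theorem for Bach-flat four-manifolds

Claude

*Autonomous unpublished manuscript*

**Contents.** 0. Introduction. 1. A choice of conformal metric. 2. Weitzenböck formulas for the divergence of $W^+$. 3. The proof of Theorem A. 4. The proofs of Theorems B and C. Appendix. References.

## 0. Introduction

How small can the self-dual Weyl curvature of a canonical metric be without vanishing? For Einstein metrics of positive scalar curvature the answer is known. Gursky and LeBrun [GL] and Gursky [Gu2] showed that either $W^+\equiv0$, or $\int|W^+|^2$ is at least the value that a Kähler–Einstein metric would have. Their proofs rest on the first order equation $\delta W^+=0$.

This conclusion is conformally invariant, but the Einstein condition is not. The natural conformal setting is the class of *Bach-flat* metrics, that is, the critical points of $g\mapsto\int|W|^2$. It contains the conformally Einstein metrics and the half conformally flat metrics. Here $W^+$ only satisfies a second order equation, which is coupled to the Ricci tensor.

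Much less is known in this setting. Chang, Gursky and Yang [CGY2] treated Bach-flat metrics of positive Yamabe invariant with $\int|W|^2=16\pi^2\chi$. Gap theorems near $S^4$ were proved in [CQY] and [LQS], and with explicit constants in [Bo], [FY] and [CC]. Zhang [Zh] obtained gaps of unspecified size near $\mathbf{CP}^2$ and $S^2\times S^2$. All of these results constrain both halves of $W$, and [CC] points out that a better gap is known for Einstein metrics.

In this paper we show that the sharp Einstein bound holds for all Bach-flat metrics of positive Yamabe invariant. Manifolds are assumed connected, and $Y$ denotes the Yamabe invariant of the conformal class.

**Theorem A.** *Let $(M^4,g)$ be a closed, oriented, Bach-flat manifold with $Y>0$ and $W^+\not\equiv0$. Then*
$$\int_M|W^+|^2\,dvol\ \ge\ \tfrac{16}{3}\pi^2\,(2\chi+3\tau).\tag{0.1}$$
*Equality holds if and only if $g$ is conformal to an Einstein metric which is Kähler, compatibly with the orientation, on $M$ or on a double cover.*

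**Remarks.**

1. We write $|W|^2=W_{ijkl}W^{ijkl}$, and $\|W\|^2=\frac14|W|^2$ for the norm as an endomorphism of $\Lambda^2$.
2. If $b^+>0$, then (0.1) holds for every metric with $Y>0$, by [Gu1]. The new case is $b^+=0$, where no harmonic form is available.
3. Among Bach-flat classes with $Y>0$, the round class is the only one on $S^4$ with $\int|W|^2<\frac{128}3\pi^2$. The Fubini–Study class, which has energy $48\pi^2$, is the only one on $\mathbf{CP}^2$ with $\int|W|^2<80\pi^2$. See Section 4.

Let $E$ be the trace-free Ricci tensor and $A=Ric-\frac16Rg$, so that $\sigma_2(A)=\frac1{24}R^2-\frac12|E|^2$. The quantities
$$w^\pm=\int\|W^\pm\|^2,\qquad \mathcal S=\int\sigma_2(A)$$
are conformal invariants. They satisfy
$$8\pi^2\chi=w^++w^-+\mathcal S,\qquad 12\pi^2\tau=w^+-w^-,\qquad \mathcal S\le\tfrac1{24}Y^2,\tag{0.2}$$
where the last relation follows by evaluating $\mathcal S$ at a Yamabe metric. In particular $4\pi^2(2\chi+3\tau)=2w^++\mathcal S$, so Theorem A can be restated as follows.

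**Theorem A′.** *Let $(M^4,g)$ be closed, oriented and Bach-flat, with $Y>0$ and $w^+\le\mathcal S$. Then either $W^+\equiv0$, or $w^+=\mathcal S$ and $g$ is conformal to an Einstein metric which is Kähler on $M$ or on a double cover.*

Applying this to both orientations gives a conformal classification, with the optimal constant.

**Theorem B.** *Let $(M^4,g)$ be a closed Bach-flat manifold with $Y>0$, $\chi>0$ and*
$$\int_M|W|^2\,dvol\le\tfrac{64}3\pi^2\chi.\tag{0.3}$$
*Then $(M,g)$ is conformal to the round $S^4$ or $\mathbf{RP}^4$, to $\mathbf{CP}^2$ with the Fubini–Study metric, or to an isometric quotient of the Einstein product $S^2\times S^2$.*

Theorem A says nothing when $2\chi+3\tau\le0$. Our method still gives a gap in part of that range.

**Theorem C.** *Let $(M^4,g)$ be closed, oriented and Bach-flat, with $Y>0$. If*
$$\int_M|W^+|^2\,dvol\le\tfrac87\pi^2(2\chi+3\tau)+\tfrac1{84}Y^2,$$
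*then $W^+\equiv0$.*

We do not claim that the constants in Theorem C are sharp. It is a nonlinear counterpart of the theorem of Gover and Gursky [GG] on Singer's conjecture, which predicts that anti-self-dual metrics with $Y>0$ are unobstructed. We do not settle that conjecture.

The idea of the proofs comes from [CGY2]. One solves a $\sigma_2$-equation in which the Weyl curvature appears as a prescribed density, and so turns the integral hypothesis into a pointwise identity. We use a fourth order regularization of that equation, as in [CY] and [CGY1], and keep the regularizing term. Gover and Gursky [GG] combined such a gauge with a Weitzenböck formula for the linearized problem, and Section 2 is close to their work in spirit.

Two further ingredients give the sharp constant. We regularize with $\Delta\big(R-\frac9{10}\cdot2\sqrt6\|W^+\|\big)$ in place of $\Delta R$; this is a variant of the modified scalar curvature of [Gu2]. We also use the resulting equation twice, once against $\|W^+\|^2$ and once as a Hardy inequality for $\delta W^+$.

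Section 1 constructs the conformal metric, and Section 2 derives the identities for Bach-flat metrics. Sections 3 and 4 contain the proofs of the theorems. The pointwise algebra is in the Appendix.

## 1. A choice of conformal metric

Throughout the paper we write
$$f=\|W^+\|,\qquad m=2\sqrt6\,f.$$
These functions are Lipschitz, and they are multiplied by $e^{-2u}$ when $g$ is replaced by $e^{2u}g$. A Kähler metric with $R\ge 0$ has $R=m$.

**Proposition 1.1.** *Let $(M^4,g_0)$ be closed and oriented, with $Y>0$ and $W^+\not\equiv0$. Let $(\varepsilon,\vartheta,\Lambda,b)$ be either $(1,\frac9{10},1,0)$ or $(3,0,12,\frac12)$, and assume*
$$\kappa:=12\,\mathcal S+bY^2-12\Lambda w^+\ge0.$$
*Then there is $u\in C^2(M)$ such that, for $g=e^{2u}g_0$, the function $H=R-\vartheta m$ is positive and of class $C^1$, and satisfies weakly*
$$-\varepsilon\Delta H=6|E|^2-\tfrac12R^2+\tfrac12\Lambda m^2+c+bY^2\Big(\frac1v-\frac{2R}r\Big).\tag{1.1}$$
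*Here $v=vol(g)$, $r=\int R\,dvol_g$, and $c=\kappa e^{-4u}/vol(g_0)$.*

Since $r^2\ge Y^2v$, the last term of (1.1) is at least $-bR^2$. Hence
$$-\varepsilon\Delta H\ge6|E|^2-(\tfrac12+b)R^2+\tfrac12\Lambda m^2+c.\tag{1.2}$$

*Proof.* In Steps 1 and 2, operators and integrals refer to $g_0$. Put $T_0=\frac12R_0g_0-Ric_0$ and $h_0=R_0-\vartheta m_0$. Then
$$h:=e^{2u}H=h_0-6\Delta u-6|\nabla u|^2 .$$
By [CGY2, (1.27)],
$$e^{4u}\sigma_2(A_g)=\sigma_2(A_0)-\operatorname{div}N,\qquad N=2\big(T_0+\nabla^2u-\Delta u-|\nabla u|^2\big)\nabla u .$$
The term $-\operatorname{div}N$ is the gradient of $\int T_0(\nabla u,\nabla u)-|\nabla u|^2\Delta u-\frac12|\nabla u|^4$.

*Step 1: minimization.* Let $h_-=\max(-h,0)$ and $\rho_0=12\sigma_2(A_0)-\frac12\Lambda m_0^2-\kappa/vol(g_0)$. On $W^{2,2}$ define
$$\begin{aligned}\mathcal F(u)={}&\int\Big\{\tfrac\varepsilon{12}(h^2+3h_-^2)+2h|\nabla u|^2+6|\nabla u|^4\Big\}\\&+\int(12T_0-2h_0g_0)(\nabla u,\nabla u)+\int\rho_0u+bY^2\big(\log r-\tfrac14\log v\big).\end{aligned}$$
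Since $\int\rho_0=-bY^2$, adding a constant to $u$ does not change $\mathcal F$. We normalize $\int u=0$.

The expression in braces is convex in $h$. It is at least $\frac1{12}h^2+2|\nabla u|^4$, because $2h_-|\nabla u|^2\le\frac14h_-^2+4|\nabla u|^4$. The logarithmic term is bounded below, by $r\ge Y\sqrt v$ and Jensen's inequality. So a minimizing sequence has $h$ bounded in $L^2$ and $\nabla u$ bounded in $L^4$, and is therefore bounded in $W^{2,2}$.

Along a subsequence, $\nabla u$ converges almost everywhere and in $L^q$ for $q<4$, and $h$ converges weakly in $L^2$ to the $h$ of the limit. By Trudinger's inequality, $e^u$ converges in every $L^q$. The first integral in $\mathcal F$ is lower semicontinuous, by convexity, nonnegativity and Egorov's theorem. The other terms converge. Thus a minimizer $u$ exists.

Set $\theta=h-3h_-$. The Euler equation is
$$\varepsilon\Delta\theta=\operatorname{div}\big(2\varepsilon\theta\nabla u-12N\big)+\rho,\qquad \rho=\rho_0+bY^2e^{4u}\Big(\frac{2R}r-\frac1v\Big).\tag{1.3}$$

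*Step 2: regularity.* We use a linear perturbation argument; compare [UV]. Write $\theta=ah$, where $a$ is measurable with values in $\{1,4\}$. The operator $L\phi=\Delta(a\Delta\phi)$ is an isomorphism from $W^{2,q}/\mathbf R$ onto the dual of $W^{2,q'}/\mathbf R$. To invert it, invert the outer Laplacian, choose the additive constant so that the quotient by $a$ has mean zero, and invert the inner Laplacian.

Write $\nabla u=\zeta+\xi$, with $\zeta$ smooth and $\|\xi\|_{L^4}$ small. Then (1.3) takes the form
$$Lu=\Delta(\xi*\nabla u)+\operatorname{div}(\xi*\nabla^2u+\xi*\xi*\nabla u)+\Delta\theta_1+\operatorname{div}N_1+\rho_1 .$$
Here $*$ denotes contractions with coefficients bounded independently of $\zeta$, and $\theta_1\in L^4$, $N_1\in L^2$, $\rho_1\in L^{3/2}$.

Regard the first two terms on the right as linear operators acting on $u$. For $q=2$ and $q=3$, the Sobolev and Hölder inequalities bound their norms by $C(\|\xi\|_4+\|\xi\|_4^2)$. The last three terms lie in the dual of $W^{2,3/2}$. For small $\xi$, this linear equation is therefore uniquely solvable modulo constants in both $W^{2,2}$ and $W^{2,3}$. Hence $u\in W^{2,3}$.

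Now (1.3) gives, in turn, $\theta\in W^{1,12/5}\subset L^6$, then $u\in W^{2,6}$, then $\theta\in W^{1,6}$. Since $h$ is a Lipschitz function of $\theta$, Schauder theory gives $u\in C^{2,1/3}$. In terms of $g$, equation (1.3) is (1.1) with $\Theta=H-3H_-$ in place of $H$ on the left. Its right side is continuous, so $\Theta\in C^1$.

*Step 3: positivity.* We now work with $g$. When $\vartheta\ne0$, the hypothesis and (0.2) give $\int m^2\le24\,\mathcal S\le Y^2$. So in both cases, for all $\phi\in W^{1,2}$,
$$\int6|\nabla\phi|^2+H\phi^2\ge\tfrac1{10}Y\|\phi\|_{L^4}^2 .\tag{1.4}$$

On $\{H<0\}$ we have $\Theta=-4H_-$, and the right side of (1.1) is at least $-\frac12H^2$. Testing the equation with $H_-$ gives $8\varepsilon\int|\nabla H_-|^2\le\int H_-^3$. Taking $\phi=H_-$ in (1.4) then forces $H_-=0$. Thus $\Theta=H\ge0$.

Finally, for a large constant $C$, equation (1.1) gives
$$-\varepsilon\Delta H+CH\ge\tfrac12(\Lambda-\vartheta^2)m^2 .$$
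The right side is nonnegative and not identically zero, so $H>0$ by the strong maximum principle. $\square$

For any $C^1$ tensor $V$ we have $\langle\nabla H,\nabla(|V|^2/H)\rangle\le|\nabla V|^2$. Testing (1.2) with $|V|^2/H$ therefore gives the Hardy inequality
$$\int\Big(6|E|^2-(\tfrac12+b)R^2+\tfrac12\Lambda m^2\Big)\frac{|V|^2}H\le\varepsilon\int|\nabla V|^2 .\tag{1.5}$$

## 2. Weitzenböck formulas for the divergence of $W^+$

We regard two-forms as skew endomorphisms, with $\langle P,Q\rangle=tr(P^TQ)$, and we put $\operatorname{div}P=\sum_i(\nabla_iP)e_i$. Choose a local frame $I_1,I_2,I_3$ of $\Lambda^+$ with $I_aI_b=-\delta_{ab}+\epsilon_{abc}I_c$. Elements of $\Lambda^-$ commute with the $I_a$.

Repeated indices are summed. Covariant derivatives include the connection on $\Lambda^+$, so we may compute at a point where $\nabla I_a=0$.

The curvature operator sends $I_a$ to
$$F_a=\tfrac1{12}RI_a+U_{ab}I_b+\beta_a,\qquad\beta_a\in\Lambda^- .$$
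Here $U$ is the symmetric trace-free matrix of $W^+$, with $|U|=f$ and eigenvalues $\lambda_a$. We have
$$W^+_{ijkl}=\tfrac12U_{ab}(I_a)_{ij}(I_b)_{kl},\qquad E=-\beta_aI_a,\qquad|E|^2=\textstyle\sum|\beta_a|^2 .$$
The curvature of $\Lambda^+$ acts by $([\nabla_i,\nabla_j]s)_a=\epsilon_{acb}(F_c)_{ij}s_b$.

The divergence of $W^+$ is represented by the triple of vector fields
$$V_a=I_b\nabla U_{ab}.$$
They satisfy $I_aV_a=0$. The Bianchi identity $\operatorname{div}(*F_a)=0$ reads
$$\operatorname{div}\beta_a=V_a+\tfrac1{12}I_a\nabla R.\tag{2.1}$$
We abbreviate $U(V,V)=U_{ab}\langle V_a,V_b\rangle$ and $E(V,V)=E(V_a,V_a)$.

Let $M_a$ be the endomorphism $X\mapsto\nabla_XV_a$. Decompose it as
$$M_a=s_a-\tfrac14Z_{ab}I_b+\gamma_a+\gamma_{ab}I_b,\qquad s_a,Z_{ab}\in\mathbf R,\quad\gamma_a,\gamma_{ab}\in\Lambda^- .$$
Thus $Z_{ab}=\operatorname{div}(I_bV_a)$. Let $\Sigma_{ab}$ be the part of $\gamma_{ab}$ symmetric in $a,b$.

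**Lemma 2.1.** *If $g$ is Bach-flat, then $s_a=0$, $Z$ is symmetric and trace-free, and $\gamma_a=-\frac12U_{ab}\beta_b$. Moreover,*
$$|\nabla V|^2=|\Sigma|^2+\tfrac14|Z|^2+\tfrac32|\gamma|^2,\qquad|\gamma|^2\le\tfrac16f^2|E|^2 .\tag{2.2}$$

*Proof.* The relation $I_aM_a=0$ says that
$$Z_{aa}=0,\qquad\gamma_{aa}=0,\qquad s_c=\tfrac14\epsilon_{abc}Z_{ab},\qquad\gamma_c=-\epsilon_{abc}\gamma_{ab}.$$
Consequently $I_aM_a^T=2s_cI_c-2\gamma_cI_c$.

By [De], Bach-flatness is equivalent to $\nabla^k\nabla^lW^+_{ikjl}+\frac12E^{kl}W^+_{ikjl}=0$. In our notation this is
$$I_aM_a^T=\tfrac12U_{ab}I_aEI_b=U_{cb}\beta_bI_c .$$
Comparing the two expressions gives $s_c=0$ and the formula for $\gamma_c$. The skew part of $\gamma_{ab}$ is $-\frac12\epsilon_{abc}\gamma_c$, which has squared norm $\frac12|\gamma|^2$. Together with $\lambda_a^2\le\frac23f^2$, this gives (2.2). $\square$

Put $\varphi=R-m$ and $p=\nabla f$.

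**Proposition 2.2.** *If $(M,g)$ is closed and Bach-flat, then*
$$\int|\Sigma|^2+\tfrac34|Z|^2+\tfrac12\varphi|V|^2\le\tfrac34\int f^2|E|^2 .\tag{2.3}$$

*Proof.* For a triple $G_c$ of two-forms, let $\mathcal T(G)=\epsilon_{abc}\langle V_a,G_cV_b\rangle$. Take $U$ diagonal. The relation $I_aV_a=0$ gives $V_3=I_2V_1-I_1V_2$, and hence
$$2\langle V_1,I_3V_2\rangle=|V|^2-2|V_3|^2,\qquad2\langle V_1,\beta_3V_2\rangle=-\langle V_a,\beta_3I_3V_a\rangle .$$
The same holds after cyclic permutations. So the self-dual and anti-self-dual parts of $F$ satisfy
$$\mathcal T(F^+)=\tfrac1{12}R|V|^2-2U(V,V),\qquad\mathcal T(F^-)=E(V,V).$$

Integrating by parts and commuting derivatives gives
$$\int(tr\,M_a)^2-tr(M_a^2)=\int Ric(V_a,V_a)+\mathcal T(F),$$
$$\int\tfrac12\epsilon_{ijkl}\nabla_jV^i_a\nabla_lV^k_a=-\tfrac12\int\mathcal T(*F).$$
In the second formula, the curvature of $TM$ drops out by the first Bianchi identity. The left integrand there is the squared norm of the $\Lambda^+$ part of $M_a$ minus that of its $\Lambda^-$ part. By Lemma 2.1, the two formulas become
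$$\int\tfrac14|Z|^2+\tfrac12|\gamma|^2-|\Sigma|^2=\int\tfrac13R|V|^2-2U(V,V)+2E(V,V),$$
$$\int\tfrac14|Z|^2-|\gamma|^2=\int-\tfrac1{24}R|V|^2+U(V,V)+\tfrac12E(V,V).$$
Subtracting the first from four times the second eliminates $E(V,V)$:
$$\int|\Sigma|^2+\tfrac34|Z|^2+\tfrac12R|V|^2-6U(V,V)=\tfrac92\int|\gamma|^2 .$$
Now use (2.2), and the bound $6U(V,V)\le\frac12m|V|^2$ from Lemma A.1. $\square$

Where $f>0$, the map $\iota(\xi)_a=f^{-1}U_{ab}I_b\xi$ embeds $TM$ isometrically in the space of triples with $I_aV_a=0$. Write
$$V=\iota(y)+V^\perp,\qquad V^\perp\perp\iota(TM).$$
Where $f=0$, put $y=0$ and $V^\perp=V$. Note that $p=0$ almost everywhere on that set.

**Proposition 2.3.** *If $(M,g)$ is closed and Bach-flat, and $\psi\ge0$ is Lipschitz, then*
$$2\int\psi\langle Z,U\rangle\ge\int2\psi|\nabla U|^2+\langle\nabla\psi,\nabla f^2\rangle+\psi\varphi f^2 .\tag{2.4}$$
*Furthermore,*
$$\int m\langle Z,U\rangle=\int m|V|^2+m\langle y,p\rangle,\tag{2.5}$$
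$$\int m|V|^2\le\int2f^2|E|^2+\sqrt6\,|E||V||p| .\tag{2.6}$$

*Proof.* We have $Z_{ab}=-\Delta U_{ab}+\frac12\epsilon_{bcd}(I_d)_{ij}[\nabla_i,\nabla_j]U_{ac}$. For diagonal $U$ this gives $Z_{11}=-\Delta U_{11}+\frac12R\lambda_1-2\lambda_1^2-4\lambda_2\lambda_3$, and cyclically. Therefore
$$\langle Z,U\rangle=-\tfrac12\Delta f^2+|\nabla U|^2+\tfrac12Rf^2-6\,tr\,U^3 .\tag{2.7}$$
Since $6\,tr\,U^3\le\sqrt6f^3=\frac12mf^2$, we obtain (2.4).

Integration by parts gives $\int m\langle Z,U\rangle=\int\langle V_a,I_b\nabla(mU_{ab})\rangle$, which is (2.5).

Finally, pair (2.1) with $mV_a$. The term in $\nabla R$ vanishes because $I_aV_a=0$. So
$$\int m|V|^2=-\int m\langle\beta_a,\gamma_a\rangle+\langle V_a,\beta_a\nabla m\rangle=\int\tfrac12mU_{ab}\langle\beta_a,\beta_b\rangle-2\sqrt6\,\langle V_a,\beta_ap\rangle .$$
Now $\lambda_a\le\sqrt{2/3}\,f$ and $\sum|\beta_ap|^2=\frac14|E|^2|p|^2$, which give (2.6). $\square$

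**Remark.** The tensors $E$, $R$, $V$ and $\nabla V$ of the metric $e^{2u}g_0$ involve at most two derivatives of $u$, and Bach-flatness is conformally invariant. By approximating $u$ in $C^2$, we see that (2.2)–(2.6) hold for the metrics of Proposition 1.1.

## 3. The proof of Theorem A

We prove Theorem A′. Suppose that $w^+\le\mathcal S$ and $W^+\not\equiv0$. Choose the metric of Proposition 1.1 with $(\varepsilon,\vartheta,\Lambda,b)=(1,\frac9{10},1,0)$. Then
$$H=\varphi+\tfrac1{10}m>0,\qquad-\Delta H=6|E|^2-\tfrac12\varphi^2-\varphi m+c .\tag{3.1}$$

*Step 1: an upper bound for the Ricci term.* Take $\psi=H$ in (2.4) and use (3.1):
$$2\int H\langle Z,U\rangle\ge\int2H|\nabla U|^2+\big(6|E|^2+c+\tfrac12\varphi^2-\tfrac9{10}\varphi m\big)f^2 .$$
Next take $\psi=m$:
$$2\int m\langle Z,U\rangle\ge\int2m|\nabla U|^2+2m|p|^2+\varphi mf^2 .$$

Add $\frac9{10}$ of the second inequality to the first. The terms $\varphi mf^2$ cancel, and the left side becomes $2\int(\varphi+m)\langle Z,U\rangle$. We use $2\varphi\langle Z,U\rangle\le\frac12\varphi^2f^2+2|Z|^2$ and (2.5) to obtain
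$$\int(6|E|^2+c)f^2+\big(2H+\tfrac95m\big)|\nabla U|^2+\tfrac95m|p|^2-2m|V|^2-2m\langle y,p\rangle\le2\int|Z|^2 .\tag{3.2}$$

*Step 2: the term $|Z|^2$.* By (1.5) and (2.2),
$$\int\big(6|E|^2-\tfrac12\varphi^2-\varphi m\big)\frac{|V|^2}H\le\int|\Sigma|^2+\tfrac14|Z|^2+\tfrac14f^2|E|^2 .$$
Add $\frac25$ of this to $\frac{14}5$ times (2.3), and discard the remaining positive multiple of $|\Sigma|^2$:
$$\int2|Z|^2+\tfrac75\varphi|V|^2+\tfrac25\big(6|E|^2-\tfrac12\varphi^2-\varphi m\big)\frac{|V|^2}H\le\tfrac{11}5\int f^2|E|^2 .\tag{3.3}$$

*Step 3: the term $m|V|^2$.* Multiply (2.6) by $\frac{15}8$. Since $6\,(\frac{15}8)^2<4\cdot\frac{12}5\cdot\frac{11}5$, the arithmetic–geometric mean inequality gives
$$\tfrac{15}8\int m|V|^2\le\int\tfrac{15}4f^2|E|^2+\tfrac{12}5\frac{|E|^2|V|^2}H+\tfrac{11}5H|p|^2 .\tag{3.4}$$

*Step 4: conclusion.* Add (3.2), (3.3) and (3.4). The terms $|Z|^2$ and $|E|^2|V|^2/H$ cancel. The coefficient of $f^2|E|^2$ is $6-\frac{11}5-\frac{15}4=\frac1{20}$. Substituting
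$$\varphi=H-\tfrac1{10}m,\qquad\tfrac12\varphi^2+\varphi m=\tfrac12H^2+\tfrac9{10}Hm-\tfrac{19}{200}m^2,$$
we arrive at the key inequality
$$\int\big(\tfrac1{20}|E|^2+c\big)f^2+\mathcal Q\le0,\tag{3.5}$$
where
$$\mathcal Q=HQ_1+mQ_0+\tfrac{19}{500}\frac{m^2}H|V|^2,$$
$$Q_1=2|\nabla U|^2-\tfrac{11}5|p|^2+\tfrac65|V|^2,\qquad Q_0=\tfrac95\big(|\nabla U|^2+|p|^2\big)-2\langle y,p\rangle-\tfrac58|V|^2 .$$

By Lemma A.2, $\mathcal Q\ge0$, and $\mathcal Q$ vanishes only where $p=0$ and $V=0$. So every term in (3.5) vanishes. Thus $f$ is a positive constant, $V=0$, $E=0$ and $c=0$. The last of these means that $w^+=\mathcal S$.

Since $e^{-2u}f_0=f$ is a positive constant, $f_0$ has no zeros and $u$ is smooth. The metric $g$ is Einstein, so $H$ is constant, and (3.1) gives $R=m$. Because $Z=0$, identity (2.7) now shows that $\nabla U=0$ and $tr\,U^3=f^3/\sqrt6$.

Hence $W^+$ is parallel, with eigenvalues $\frac R6,-\frac R{12},-\frac R{12}$. Its top eigenline is parallel, and gives a Kähler form on $M$ or on a double cover.

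Conversely, such an Einstein metric has $E=0$ and $R=m$, so $w^+=\mathcal S$. $\square$

## 4. The proofs of Theorems B and C

*Proof of Theorem B.* By (0.2), condition (0.3) says that $\int\|W\|^2\le2\mathcal S$. Since $\chi>0$, it follows that $\mathcal S>0$. By [CGY1], a conformal class with $Y>0$ and $\mathcal S>0$ contains a metric of positive Ricci curvature. So $\pi_1(M)$ is finite, and the universal cover satisfies the same hypotheses.

Assume first that $M$ is simply connected, and orient it so that $w^-\le w^+$. Then $w^-\le\mathcal S$.

Suppose $w^-<\mathcal S$. Theorem A′ for the opposite orientation gives $W^-\equiv0$. The Bochner formula for a conformal metric with $R>0$ then gives $b^-=0$. Hence
$$\chi=2+\tau,\qquad w^+=12\pi^2\tau,\qquad\mathcal S=4\pi^2(4-\tau),$$
and $w^+\le2\mathcal S$ forces $\tau\le1$.

- If $\tau=0$, then $W\equiv0$, and $M$ is conformal to $S^4$ by Kuiper's theorem [Ku].
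- If $\tau=1$, then $w^+=\mathcal S$, so by Theorem A′ the class contains an Einstein metric. This metric is self-dual with $R>0$, so it is the Fubini–Study metric by Hitchin's theorem [Hi].

Suppose instead that $w^-=\mathcal S$. Then $w^+=\mathcal S$ as well. Section 3 gives an Einstein metric in $[g]$ with $W^+$ parallel, and another with $W^-$ parallel. By Obata's theorem [Ob] they are homothetic. So $M$ is an Einstein symmetric space of compact type on which neither half of $W$ vanishes. It is therefore $S^2\times S^2$.

In general, the deck group acts freely and conformally on one of these three models. On $S^4$ it is conjugate to a group of isometries, so $M$ is $S^4$ or $\mathbf{RP}^4$. On the other two models it acts by isometries, again by [Ob]. On $\mathbf{CP}^2$ it is trivial, since its order divides $\tau=1$. $\square$

Remark 3 of the Introduction follows in the same way. On $S^4$ the stated bound is $w^\pm<\mathcal S$. On $\mathbf{CP}^2$ it is $w^-<\mathcal S$.

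*Proof of Theorem C.* By (0.2), the hypothesis is equivalent to $12w^+\le\mathcal S+\frac1{24}Y^2$. Suppose $W^+\not\equiv0$. Proposition 1.1 with the parameters $(3,0,12,\frac12)$ gives a conformal metric with
$$R>0,\qquad-3\Delta R\ge6|E|^2-R^2+6m^2 .\tag{4.1}$$

By (1.5) and (2.2),
$$\int\Big(\frac{6m^2}R-R\Big)|V|^2\le3\int|\Sigma|^2+\tfrac14|Z|^2+\tfrac14f^2|E|^2 .$$
Add $\frac1{40}$ of this to (2.3). The coefficient of $|V|^2$ becomes $\frac{19}{40}R+\frac3{20}m^2/R-\frac12m$, which is nonnegative. Therefore
$$\int|Z|^2\le\tfrac{41}{39}\int f^2|E|^2\le\tfrac{16}{15}\int f^2|E|^2 .\tag{4.2}$$

On the other hand, $|Z|^2\ge\frac{16}{15}R\langle Z,U\rangle-(\frac8{15})^2R^2f^2$. Using (2.4) with $\psi=R$, and then (4.1), we obtain
$$\int|Z|^2\ge\tfrac8{15}\int\big(2|E|^2+\tfrac2{15}R^2-Rm+2m^2\big)f^2 .$$
The quadratic form $\frac2{15}R^2-Rm+2m^2$ is positive definite. Comparison with (4.2) gives $f\equiv0$, a contradiction. $\square$

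## Appendix

**Lemma A.1.** *We have $U(V,V)\le f|V|^2/\sqrt6$ and, almost everywhere,*
$$|\nabla U|^2\ge|p|^2+\tfrac23|y-p|^2+\tfrac25|V^\perp|^2 .\tag{A.1}$$

*Proof.* Diagonalize $U$. The three vectors $I_1V_1$, $I_2V_2$, $I_3V_3$ sum to zero. The compression of $\operatorname{diag}(\lambda_a)$ to the plane $x_1+x_2+x_3=0$ has trace $0$ and squared norm $\frac13f^2$. Its eigenvalues are therefore $\pm f/\sqrt6$, which proves the first claim.

For a symmetric trace-free matrix $N_{ab}$ of vectors, put $(\mathcal DN)_a=I_bN_{ab}$. On triples with $I_aV_a=0$ we have
$$(\mathcal D^*V)_{ab}=-\tfrac12(I_aV_b+I_bV_a),\qquad\mathcal D\mathcal D^*=\tfrac52 .$$
Since $V=\mathcal D(\nabla U)$, this gives $|\nabla U|^2\ge\frac25|V|^2$. That is (A.1) almost everywhere on $\{f=0\}$.

Where $f>0$, let $\hat U=U/f$ and write $\nabla U=p\otimes\hat U+N$, with $N\perp TM\otimes\hat U$. We have $\mathcal D(\xi\otimes\hat U)=\iota(\xi)$ for every vector $\xi$. Taking $\xi=y-p$, we get $\mathcal DN=\iota(\xi)+V^\perp$. Define
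$$N'=\mathcal D^*\big(\tfrac23\iota(\xi)+\tfrac25V^\perp\big)-\tfrac23\,\xi\otimes\hat U .$$
Both $\langle N,N'\rangle$ and $|N'|^2$ equal $\frac23|\xi|^2+\frac25|V^\perp|^2$. Hence $|N|^2\ge|N'|^2$, which is (A.1). $\square$

**Lemma A.2.** *If $H>0$ and $m\ge0$, then $\mathcal Q\ge c_1H(|p|^2+|V|^2)$ for an absolute constant $c_1>0$.*

*Proof.* Use (A.1) and $|V|^2=|y|^2+|V^\perp|^2$ to get
$$Q_1\ge\tfrac{17}{15}|p|^2-\tfrac83\langle y,p\rangle+\tfrac{38}{15}|y|^2+2|V^\perp|^2,$$
$$Q_0\ge\tfrac{24}5|p|^2-\tfrac{22}5\langle y,p\rangle+\tfrac{23}{40}|y|^2+\tfrac{19}{200}|V^\perp|^2 .$$

Let $\ell=\frac32y-\frac35p$. Since $4\cdot\frac{19}{500}>(\frac38)^2$,
$$H|\ell|^2+\tfrac{19}{500}\frac{m^2}H|V|^2\ge\tfrac38m\langle y,\ell\rangle .$$
It follows that $\mathcal Q\ge H(Q_1-|\ell|^2)+m\big(Q_0+\frac38\langle y,\ell\rangle\big)$. The two brackets satisfy
$$Q_1-|\ell|^2\ge\tfrac{58}{75}|p|^2-\tfrac{13}{15}\langle y,p\rangle+\tfrac{17}{60}|y|^2+2|V^\perp|^2,$$
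$$Q_0+\tfrac38\langle y,\ell\rangle\ge\tfrac{24}5|p|^2-\tfrac{37}8\langle y,p\rangle+\tfrac{91}{80}|y|^2 .$$
Both right sides are positive definite in the variables they contain, because
$$\big(\tfrac{13}{15}\big)^2<0.76<0.87<4\cdot\tfrac{58}{75}\cdot\tfrac{17}{60},\qquad\big(\tfrac{37}8\big)^2<21.4<21.84=4\cdot\tfrac{24}5\cdot\tfrac{91}{80}.\qquad\square$$
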